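\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newtheorem{conjecture}[theorem]{\bf Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
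\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\g}{\widetilde{\tau}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sym}[2]{\Big(\frac{#1}{#2}\Big)_{\!n}}

\begin{document}
\title{Gauss sums of fixed order over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalised Gauss sums of the Hecke characters of a fixed
order $n\geq 3$, over any number field, are equidistributed on the unit circle.
Over $\Q$, the metaplectic methods of Kubota and Patterson reach only the
orders $3$, $4$ and $6$. For Dirichlet characters we show that conductors with
two prime factors suffice. For prime conductors we prove equidistribution up
to a discrepancy of $O(n^{-1/2+\eps})$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and statement of results}
Let $e(x):=e^{2\pi i x}$. The normalised Gauss sum of a primitive Dirichlet
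character $\chi$ modulo $q$,
\[
\g(\chi):=\frac{1}{\sqrt q}\sum_{x \bmod q}\chi(x)\,e\Big(\frac xq\Big),
\]
lies on the unit circle. Up to a power of $i$ it is the root number of
$L(s,\chi)$. Gauss showed that it equals $1$ or $i$ when $\chi$ is quadratic.
At the other extreme, Deligne's bound for hyper-Kloosterman sums implies that
$\g(\chi)$ becomes equidistributed as $\chi$ runs over all the characters to a
large prime modulus, see \cite{Ka,RL}.

The distribution for characters of a fixed order $n\geq3$ is a problem that
goes back to Kummer. Heath-Brown and Patterson \cite{HBP} proved
equidistribution for $n=3$ and prime conductors. The lower order bias in that
case was established by Dunn and Radziwi\l\l\ \cite{DR} under the Generalised
Riemann Hypothesis, and an unconditional proof is announced in \cite{OAI}.
Patterson \cite{Pat} proved equidistribution at primes for Gauss sums of every
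order $n\geq3$ over a field containing the group $\mu_n$ of $n$th roots of
unity. These works rely on Kubota's Eisenstein series on the $n$-fold cover of
$\operatorname{SL}_2$, and that cover requires $\mu_n$ to lie in the ground
field.

Patterson's sums are not the same as the sums $\g(\chi)$. Let $(\delta)$ be
the different of $\Q(\mu_n)$, let $\pi\in\Z[\mu_n]$ have prime norm
$p\equiv1\pmod n$, and let $\chi_\pi$ be the Dirichlet character
$(\frac{\cdot}{\pi})_n$ modulo $p$. The trace of $p/(\delta\pi)$ is an integer
congruent to $p/(\delta\pi)$ modulo $\pi$. Hence
\begin{equation}\label{spin}
\g(\chi_\pi)=\overline{\sym{\delta}{\pi}}\,
\prod_{\sigma\neq1}\sym{\sigma\pi}{\pi}\cdot
\frac1{\sqrt p}\sum_{x\bmod \pi}\sym{x}{\pi}
e\Big(\operatorname{Tr}\frac{x}{\delta\pi}\Big),
\end{equation}
where $\sigma$ runs over $\operatorname{Gal}(\Q(\mu_n)/\Q)$. The last sum is
the one treated in \cite{Pat}. For $n\in\{3,4,6\}$ the product is the single
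symbol $(\overline\pi/\pi)_n$, which is evaluated by reciprocity. This is how
metaplectic results are transferred to Dirichlet characters in \cite{BY,GZ}.
For other $n$ the product involves spins in the sense of Friedlander, Iwaniec,
Mazur and Rubin \cite{FIMR}, and the transfer breaks down. To our knowledge,
the equidistribution of $\g(\chi)$ has not been proved for any of these
orders, whether the conductor is prime or not.

In this paper we prove equidistribution for the family of all characters of
order $n$, for every $n\geq3$ and over every number field.

To state the results, let $F$ be a number field. Let $\XX_n(X)$ be the set of
primitive ray class characters of $F$ of order $n$ whose conductor has norm at
most $X$. The definition of $\g(\chi)$ for such characters is recalled in
\S\ref{gausssec}. The \emph{signature} of $\chi$ is the set of real places at
which it ramifies. Put $U:=(\Z/n\Z)^\times$. For
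$\bt=(t_1,\dots,t_s)\in U^s$ and $u\in U$ let
\[
\g_{\bt}(\chi):=\prod_{i=1}^s\g(\chi^{t_i})
\quad\text{and}\quad
\theta_{\bt}(u):=\sum_{i=1}^s\Big(\Big\{\frac{ut_i}{n}\Big\}-\frac12\Big),
\]
where $\{\cdot\}$ is the fractional part. We call $\bt$ \emph{balanced} if
$\theta_{\bt}$ vanishes identically on $U$. For example $\bt=(1,-1)$ is
balanced, and in that case $\g_{\bt}(\chi)=\pm1$ depends only on the
signature.

\begin{theorem}\label{mainthm}
Let $F$ be a number field and $n\geq3$. There exists $c=c(F,n)>0$ such that
for every unbalanced $\bt$ and every non-zero ideal $\fm$ of $\OO_F$ we have
\[
\sum_{\chi\in\XX_n(X)}\chi(\fm)\,\g_{\bt}(\chi)
\ll_{F,n,\bt,\fm}\frac{|\XX_n(X)|}{(\log X)^{c}},
\]
as $X\to\infty$. The same bound holds for the part of the sum with any given
signature. If $F=\Q$ one can take $c=1/4$.

In particular, both the Gauss sums $\g(\chi)$ and the root numbers of
$L(s,\chi)$ are equidistributed on the unit circle as $\chi$ runs over the
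characters of order $n$.
\end{theorem}

\begin{remark}
Let $E/\Q$ be an elliptic curve of conductor $m$ and root number $w(E)$. If the
conductor of $\chi$ is prime to $m$, then $L(s,E\otimes\chi)$ has root number
$w(E)\chi(m)\g(\chi)^2$. Such $\chi$ make up a positive proportion of
$\XX_n(X)$. Thus the root numbers of the order $n$ twists of $E$ are
equidistributed too.
\end{remark}

Kummer phrased his problem in terms of Gaussian periods. The period of an
abelian field $L$ of conductor $q$ is
$\eta_L:=\operatorname{Tr}_{\Q(\mu_q)/L}\,e(1/q)$.

\begin{corollary}\label{periodcor}
Let $\ell$ be an odd prime, and let $L$ run over the cyclic extensions of $\Q$
of degree $\ell$, ordered by their conductor $q$. Then $\ell\eta_L/\sqrt q$
converges in distribution to
\[
2\cos\phi_1+\dots+2\cos\phi_{(\ell-1)/2},
\]
where the $\phi_j$ are independent and uniform on $[0,2\pi]$.
\end{corollary}

We next restrict the conductor. Let $\XX_{n,r}(X)$ be the set of Dirichlet
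characters $\chi_1\cdots\chi_r$, where each $\chi_j$ has order $n$ and prime
conductor $p_j$, the $p_j$ are distinct, and $p_1\cdots p_r\leq X$. By the
prime number theorem in arithmetic progressions,
$|\XX_{n,r}(X)|\asymp X(\log\log X)^{r-1}/\log X$.

\begin{theorem}\label{rthm}
Let $n\geq3$, $r\geq2$, and let $\bt$ be unbalanced. Then
\[
\sum_{\chi\in\XX_{n,r}(X)}\g_{\bt}(\chi)\ll_{n,r,\bt}\frac{X}{\log X}.
\]
In particular, the $\g(\chi)$ with $\chi\in\XX_{n,r}(X)$ become
equidistributed as $X\to\infty$.
\end{theorem}

For $r=1$ this bound would be trivial, and we do not prove the following.

\begin{conjecture}\label{primeconj}
For every $n\geq3$, the $\g(\chi)$ with $\chi\in\XX_{n,1}(X)$ become
equidistributed as $X\to\infty$.
\end{conjecture}

We do show that the conjecture holds up to an error that tends to zero with
$n$. For a prime $p\equiv1\pmod n$, let $D_n(p)$ be the discrepancy on the
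unit circle of the $\varphi(n)$ points $\g(\chi)$, where $\chi$ runs over the
characters of order $n$ modulo $p$.

\begin{theorem}\label{primethm}
For $n\geq3$ and $\eps>0$ we have
\[
\limsup_{X\to\infty}\frac1{\pi(X;n,1)}
\sum_{\substack{p\leq X\\ p\equiv1\ (\mathrm{mod}\ n)}}D_n(p)
\ll_\eps n^{-1/2+\eps}.
\]
Hence for any arc $I$, and $X$ large in terms of $n$, the proportion of
$\chi\in\XX_{n,1}(X)$ with $\g(\chi)\in I$ is
$|I|/2\pi+O_\eps(n^{-1/2+\eps})$.
\end{theorem}

\subsection{Overall strategy of the paper}\label{overall}
We sketch the argument for $F=\Q$ and the Weyl sums $\sum\g(\chi)^k$. We
pretend that every local component of $\chi$ has order $n$. The characters are
then the residue symbols $\chi_{\fA}=(\frac{\cdot}{\fA})_n$, where $\fA$ is an
ideal of $\Z[\mu_n]$ of squarefree norm, and
\begin{equation}\label{tmsketch}
\g(\chi_{\fA\fB})=\g(\chi_{\fA})\g(\chi_{\fB})
\sym{N\fB}{\fA}\sym{N\fA}{\fB}.
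\end{equation}
There are two cases.

If $n\nmid 2k$, the $k$th power of the product of symbols in \eqref{tmsketch}
oscillates. As in \cite{HBP}, this gives cancellation in bilinear (Type-II)
sums. We have no automorphic form with which to treat linear (Type-I) sums,
so we avoid them. We insert $\log N\fC=\sum_{\fP\mid\fC}\log N\fP$, as
Montgomery and Vaughan \cite{MV} did for exponential sums with multiplicative
coefficients. The result is a bilinear sum in a prime $\fP$ and a cofactor
$\fB$. When one variable is short we use a large sieve inequality that loses
nothing in the long variable (\S\ref{sievesec}). When both are long we use
H\"older's inequality to unbalance them, as in \cite{FI,FIMR}
(\S\ref{type2sec}). We save a factor $\log X$, uniformly over multiplicative
twists (\S\ref{logsec}). The uniformity lets us work with a convenient set of
primes and absorb the rest of $\chi$ into the twist, and this is how we reach
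general $F$.

If $n\mid2k$, the symbols do not oscillate. In that case $\g(\chi_{\fP})^{2k}$
is a Hecke character of infinite order, by a theorem of Weil \cite{We}. This
forces cancellation among the characters of a single conductor.

For Theorem \ref{primethm} we regard a Weyl sum modulo $p$ as one value of a
Fourier transform on $\Z/n\Z$. The even moments of this transform involve only
those products of Gauss sums to which Weil's theorem applies. The problem then
reduces to counting balanced tuples (\S\ref{primesec}).

\section{Conventions}
Until \S\ref{primesec}, implied constants may depend on $F$, $n$, $\bt$, $\fm$,
$r$ and $\eps$. The value of $\eps>0$ may change from line to line. We write
$a\sim A$ for $A<a\leq2A$.

We put $K:=F(\mu_n)\subset\mathbb C$ and $d:=[K:\Q]$. The field $K$ is totally
complex. Lower case Gothic letters denote non-zero integral ideals of $F$, and
upper case ones denote those of $K$. The letters $\fp$ and $\fP$ are reserved
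for primes, and $N$ is the absolute norm. A ray class character is extended by
zero to the ideals that are not prime to its modulus. We represent the entries
of $\bt$ by integers in $[1,n-1]$ and put
\[
k=k(\bt):=t_1+\dots+t_s.
\]

\section{Gauss sums of order $n$}\label{gausssec}

\subsection{Ray class characters}
A reference for this subsection is \cite[Chap.~VII]{Ne}. Let $\chi$ be a
primitive ray class character of $F$ with finite conductor $\ff$. Let $\chi_f$
be the character of $(\OO_F/\ff)^\times$ with $\chi_f(x)=\chi((x))$ for
totally positive $x$. We call the factors of $\chi_f$ at the primes dividing
$\ff$ the \emph{local components} of $\chi$. They determine $\chi$ up to a
character of the narrow class group.

Let $\mathfrak d$ be the different of $F$. Choose a totally positive
$\gamma\in F$ such that $\gamma\ff\mathfrak d$ is integral and prime to $\ff$.
Then
\begin{equation}\label{gaussdef}
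\g(\chi):=\frac{\chi(\gamma\ff\mathfrak d)}{\sqrt{N\ff}}
\sum_{x\bmod\ff}\chi_f(x)\,e(\operatorname{Tr}\gamma x)
\end{equation}
has modulus $1$ and does not depend on $\gamma$. The root number of
$L(s,\chi)$ is $i^{-a}\g(\chi)$, where $a$ is the size of the signature. We
have
\begin{equation}\label{conj}
\overline{\g(\chi)}=\chi_f(-1)\,\g(\overline\chi).
\end{equation}
If $\chi,\chi'$ have coprime conductors $\ff,\ff'$, the Chinese remainder
theorem gives $\g(\chi\chi')=\chi(\ff')\chi'(\ff)\g(\chi)\g(\chi')$. If also
$\chi^n=\chi'^n=1$, then raising to a power $t\in U$ preserves conductors, and
so
\begin{equation}\label{crt}
\g_{\bt}(\chi\chi')=\chi(\ff')^k\chi'(\ff)^k\,\g_{\bt}(\chi)\g_{\bt}(\chi').
\end{equation}

\subsection{Twisted multiplicativity}
Fix a finite set $S$ of primes of $F$ that generates the narrow class group,
and let $E$ be the group of totally positive $S$-units. For each $\fb$ there
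is a totally positive $x(\fb)\in F$ such that $x(\fb)^{-1}\fb$ is supported on
$S$. It is unique up to $E$. The field $M:=K(E^{1/n})$ is a finite Galois
extension of $F$, and it is abelian over $K$. We put
\[
\kappa:=\frac1{[M:K]}.
\]

We call $\fp$, and any $\fP$ above it, \emph{admissible} if $\fp\notin S$,
$\fp\nmid n$, and $\fp$ splits completely in $M$. For admissible $\fP$ we have
$\OO_K/\fP=\OO_F/\fp$, and every element of $E$ is an $n$th power modulo
$\fP$. Hence
\[
\chi_{\fP}(\fb):=\sym{x(\fb)}{\fP}
\]
is a well-defined ray class character of $F$, of order $n$ and conductor
$\fp$. Its local component is $(\frac{\cdot}{\fP})_n$. If
$\sigma\in\operatorname{Gal}(K/F)$ acts on $\mu_n$ as the $u$th power, then
$\chi_{\sigma\fP}=\chi_{\fP}^u$. In particular, the $[K:F]$ primes above $\fp$
give distinct local components.

Let $\II$ be the set of products of admissible primes of $K$ that lie above
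distinct primes of $F$. For $\fA\in\II$, the character
$\chi_{\fA}:=\prod_{\fP\mid\fA}\chi_{\fP}$ has conductor $N_{K/F}\fA$. We
write $x_{\fA}:=x(N_{K/F}\fA)$.

When $F=\Q$ we take $S=\emptyset$. Then $M=K$, $\kappa=1$, and every
$p\equiv1\pmod n$ is admissible. The set $\XX_{n,r}(X)$ consists of the
$\chi_{\fA}$ for which $\fA\in\II$ has $r$ prime factors and $N\fA\leq X$.

Put $G(\fA):=\g_{\bt}(\chi_{\fA})$ for $\fA\in\II$, and $G(\fA):=0$ otherwise.
For $\fA\in\II$ and $\fB$ prime to $n$ and $S$, put
\[
\Psi_{\fA}(\fB):=\chi_{\fA}(N_{K/F}\fB)^k\sym{x_{\fA}}{\fB}^{k},
\]
and put $\Psi_{\fA}(\fB):=0$ for all other $\fB$. Then \eqref{crt} gives
\begin{equation}\label{tm}
G(\fA\fB)=G(\fA)G(\fB)\Psi_{\fA}(\fB)\quad\text{for}\quad\fA,\fB\in\II.
\end{equation}
Both sides vanish if $N_{K/F}\fA$ and $N_{K/F}\fB$ are not coprime.

\begin{lemma}\label{charlem}
For $\fA\in\II$, the function $\Psi_{\fA}$ is a ray class character of $K$ to
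a modulus of norm $O((N\fA)^d)$. If $n\nmid2k$ and $\fA,\fA'\in\II$ satisfy
$N\fA\neq N\fA'$, then $\Psi_{\fA}\overline{\Psi_{\fA'}}$ is not principal.
\end{lemma}

\begin{proof}
The conductor of $K(x_{\fA}^{1/n})/K$ is bounded at the primes above $n$ and
$S$. Elsewhere the extension is tame, and it ramifies only at divisors of
$N_{K/F}\fA$. By Artin reciprocity, $\Psi_{\fA}$ is therefore a ray class
character modulo a fixed ideal times $(N_{K/F}\fA)\OO_K$. This proves the
first claim.

For the second claim, note that $N_{K/F}\fA$ and $N_{K/F}\fA'$ are distinct and
squarefree. After swapping $\fA$ and $\fA'$ if necessary, there is a prime
$\fP\mid\fA$ lying above some $\fp\nmid N_{K/F}\fA'$. Choose $\beta\in\OO_K$
with the following properties:
\begin{itemize}
\item $\beta$ is a primitive root modulo $\fP$;
\item $\beta\equiv1$ modulo every other prime of $K$ dividing
$N_{K/F}(\fA\fA')$;
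\item $\beta$ is a unit and a local $n$th power at each prime above $n$ or $S$.
\end{itemize}
Since $\fp$ splits completely in $K$, we have
$N_{K/F}\beta\equiv\beta\pmod{\fP}$. Also $N_{K/F}\beta\equiv1$ modulo the
other prime factors of $\fA\fA'$. Hence
\[
\chi_{\fA}\big((N_{K/F}\beta)\big)=\sym{\beta}{\fP}
\quad\text{and}\quad
\chi_{\fA'}\big((N_{K/F}\beta)\big)=1.
\]
Here we used that $N_{K/F}\beta$ is totally positive, because $K$ is totally
complex. In the power reciprocity law for $\beta$ and $x_{\fA}$, or for
$\beta$ and $x_{\fA'}$, the Hilbert symbols above $n$, $S$ and $\infty$ are all
trivial. Therefore
\[
\sym{x_{\fA}}{\beta}=\prod_{\fP'\mid N_{K/F}\fA}\sym{\beta}{\fP'}
=\sym{\beta}{\fP}
\quad\text{and}\quad
\sym{x_{\fA'}}{\beta}=1.
\]
Thus $\Psi_{\fA}\overline{\Psi_{\fA'}}$ takes the value $(\beta/\fP)_n^{2k}$ at
$(\beta)$. This is not $1$, since $(\beta/\fP)_n$ has order $n$.
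\end{proof}

\subsection{Jacobi sums}
We call a unitary Hecke character \emph{angular} if, at some complex place,
its restriction to the unit circle is non-trivial. This property is preserved
by taking non-zero powers, by twisting with characters of finite order, and by
composing with a norm. For a fixed angular character $\xi$, the prime number
theorem for Hecke characters (see \cite[\S5.10]{IK}) gives
\begin{equation}\label{hecke}
\sum_{N\fP\leq Y}\xi(\fP)\ll_\xi\frac{Y}{(\log 2Y)^2}.
\end{equation}

For a prime $\fP$ of $\Q(\mu_n)$ with prime norm $p\nmid n$, and
$t\not\equiv0\pmod n$, put
\[
g_t(\fP):=\frac1{\sqrt p}\sum_{x\bmod p}\sym{x}{\fP}^te\Big(\frac xp\Big).
\]
Let $\sigma_u$ be the automorphism of $\Q(\mu_n)$ that acts on $\mu_n$ as the
$u$th power. The definition of $\theta_{\bt}$ makes sense for any tuple of
non-zero residues modulo $n$.

\begin{theorem}[Weil \cite{We}]\label{weil}
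Let $t_1,\dots,t_s$ be non-zero residues modulo $n$ with sum zero. There is a
unitary Hecke character $\xi_{\bt}$ of $\Q(\mu_n)$, to a modulus that is a
power of $n$, such that
\[
\xi_{\bt}(\fP)=(-1)^s\prod_{i=1}^s g_{t_i}(\fP)
\]
for all $\fP\nmid n$ of prime norm. If $\alpha$ is congruent to $1$ to this
modulus, then
\[
\xi_{\bt}((\alpha))=\prod_{u\in U/\{\pm1\}}
\Big(\frac{\sigma_u^{-1}\alpha}{|\sigma_u^{-1}\alpha|}\Big)^{-2\theta_{\bt}(u)}.
\]
In particular, $\xi_{\bt}$ is angular unless $\theta_{\bt}=0$.
\end{theorem}

\begin{lemma}\label{hlem}
Let $\bt$ be unbalanced with $n\mid2k$. For admissible $\fp$ and any
$\fP\mid\fp$ put
\[
h(\fp):=\Big|\sum_{u\in U}\chi_{\fP}^u(\fm)\,\g_{\bt}(\chi_{\fP}^u)\Big|.
\]
Then for $X\geq3$,
\[
\sum_{\substack{N\fp\leq X\\ \fp\ \mathrm{admissible}}}\frac{h(\fp)}{N\fp}
\leq\frac34\cdot\frac{\varphi(n)}{[M:F]}\log\log X+O(1).
\]
\end{lemma}

\begin{proof}
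We may discard the primes that divide $\fm$ and those whose norm is not prime.
For the remaining $\fP$, let $\fP_0$ be the prime of $\Q(\mu_n)$ below $\fP$.
By \eqref{gaussdef} there is a $\zeta\in\mu_n$ such that
$\g(\chi_{\fP}^t)=\zeta^tg_t(\fP_0)$ for all $t\in U$. Since $\zeta^{2k}=1$,
it follows from \eqref{conj} that the quotient of the terms $u$ and $-u$ in
$h(\fp)$ is
\[
\rho_u(\fP):=\sym{(-1)^kx(\fm)^2}{\fP}^u\,\prod_{i=1}^sg_{ut_i}(\fP_0)^2.
\]
We apply Theorem \ref{weil} to the tuple $(u\bt,u\bt)$ and compose with the
norm from $K$. This shows that $\rho_u$ is the restriction of an angular
character of $K$.

For $|z|=1$ we have
$|1+z|\leq1+\frac14|1+z|^2=\frac12(3+\operatorname{Re}z)$. Pairing $u$ with
$-u$ therefore gives
\[
h(\fp)\leq\frac12\sum_{u\in U}|1+\rho_u(\fP)|
\leq\frac34\varphi(n)+\frac14\sum_{u\in U}\operatorname{Re}\rho_u(\fP).
\]
We average this over $\fP\mid\fp$ and sum over $\fp$. The admissible $\fp$
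have density $1/[M:F]$, which gives the main term. As $M/K$ is abelian,
admissibility of a prime $\fP$ of prime norm is detected by finitely many
characters of finite order, with finitely many exceptions. So \eqref{hecke}
and partial summation show that the $\rho_u$ contribute $O(1)$.
\end{proof}

\section{A large sieve inequality with one short variable}\label{sievesec}
Throughout \S\S\ref{sievesec}--\ref{logsec} we assume that $n\nmid2k$. We use a
weak form of Landau's extension \cite{La} of the P\'olya--Vinogradov
inequality. If $\Psi$ is a non-principal ray class character of $K$ to a
modulus of norm $Q$, then for all $Y>0$,
\begin{equation}\label{landau}
\sum_{N\fB\leq Y}\Psi(\fB)\ll QY^{1-1/d}.
\end{equation}
Put $C:=4d(d+1)$.

\begin{prop}\label{sieveprop}
Let $A\geq1$ and $Y\geq A^C$. For each $\fA\in\II$ with $N\fA\leq A$, let
$|\alpha_{\fA}|\leq1$ and $0<Y_{\fA}\leq Y$. Put
\[
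T(\fB):=\sum_{\substack{\fA\in\II,\ N\fA\leq A\\ Y_{\fA}\geq N\fB}}
\alpha_{\fA}\Psi_{\fA}(\fB).
\]
Then
\begin{align}
\sum_{N\fB\leq Y}|T(\fB)|^2&\ll YA^{1+\eps};\label{ls1}\\
\sum_{N\fP\leq Y}|T(\fP)|^2\log N\fP&\ll YA^{1+\eps}.\label{ls2}
\end{align}
\end{prop}

\begin{proof}
Let $1\leq z\leq Y^{1/(8d)}$. Selberg's sieve provides real weights
$\lambda_{\fD}$, supported on $N\fD\leq z$, with $\lambda_{(1)}=1$ and
$|\lambda_{\fD}|\leq1$, such that
\begin{equation}\label{selberg}
\nu(\fB):=\Big(\sum_{\fD\mid\fB}\lambda_{\fD}\Big)^2
\quad\text{satisfies}\quad
\sum_{N\fB\leq Y}\nu(\fB)\ll\frac Y{\log2z}.
\end{equation}
Opening the square gives
\[
\sum_{N\fB\leq Y}\nu(\fB)|T(\fB)|^2\leq\sum_{\fA,\fA'}
\Big|\sum_{N\fB\leq\min(Y_{\fA},Y_{\fA'})}
\nu(\fB)\Psi_{\fA}\overline{\Psi_{\fA'}}(\fB)\Big|.
\]
There are $O(A^{1+\eps})$ pairs with $N\fA=N\fA'$, and for these we use
\eqref{selberg}. For each of the other $O(A^2)$ pairs, Lemma \ref{charlem}
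shows that $\Psi_{\fA}\overline{\Psi_{\fA'}}$ is non-principal, to a modulus of
norm $O(A^{2d})$. We expand $\nu$ and apply \eqref{landau} to each of the
$O(z^2)$ resulting sums. These pairs contribute
\[
\ll A^{2d+2}z^2Y^{1-1/d}\leq Y^{1-1/(4d)}.
\]
Thus
\begin{equation}\label{weighted}
\sum_{N\fB\leq Y}\nu(\fB)|T(\fB)|^2\ll\frac{YA^{1+\eps}}{\log2z}.
\end{equation}
Taking $z=1$ gives \eqref{ls1}.

For \eqref{ls2} take $z=Y^{1/(8d)}$. If $z<N\fP\leq Y$, then $\nu(\fP)=1$ and
$\log N\fP\ll\log2z$, so these primes are covered by \eqref{weighted}. The
primes with $N\fP\leq z$ contribute $O(zA^2)=O(Y)$.
\end{proof}

\section{Type-II estimates}\label{type2sec}

\begin{prop}\label{type2prop}
For every $\eta>0$ there exists $\delta>0$ with the following property. If
$|\alpha_{\fA}|,|\beta_{\fB}|\leq1$, then
\[
\sum_{\substack{\fA\in\II,\ N(\fA\fB)\leq X\\ N\fA,\,N\fB>X^\eta}}
\alpha_{\fA}\beta_{\fB}\Psi_{\fA}(\fB)\ll_\eta X^{1-\delta}.
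\]
\end{prop}

\begin{proof}
We split the sum into $O((\log X)^2)$ ranges $N\fA\sim A$, $N\fB\sim B$, with
$A,B\geq X^\eta$ and $AB\leq X$. Let $X_0:=\lfloor X\rfloor+\frac12$. For
integers $1\leq m\leq4X$ we have
\[
\mathbf 1_{m\leq X}=\frac1\pi\int_{-X^2}^{X^2}m^{iv}\,
\frac{\sin(v\log X_0)}{v}\,dv+O(X^{-1}).
\]
This removes the condition $N(\fA\fB)\leq X$ at the cost of a factor $\log X$,
and the twists by $N(\fA\fB)^{iv}$ can be absorbed into the coefficients. It
remains to bound
\[
\Sigma:=\sum_{\substack{\fA\in\II\\ N\fA\sim A}}
\Big|\sum_{N\fB\sim B}\beta_{\fB}\Psi_{\fA}(\fB)\Big|.
\]

Let $j:=\lceil2C/\eta\rceil$ and $Y:=(2B)^j$, so that $Y\geq(2A)^C$ for
$X\geq2$. We apply H\"older's inequality and use that $\Psi_{\fA}$ is
completely multiplicative. For some $\alpha'_{\fA}$ of modulus $1$ we obtain
\[
\Sigma^j\ll A^{j-1}\sum_{\fA}\alpha'_{\fA}
\Big(\sum_{N\fB\sim B}\beta_{\fB}\Psi_{\fA}(\fB)\Big)^j
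\leq A^{j-1}\sum_{N\fC\leq Y}d_j(\fC)
\Big|\sum_{\fA}\alpha'_{\fA}\Psi_{\fA}(\fC)\Big|,
\]
where $d_j$ is the $j$-fold divisor function. The divisor bound, the
Cauchy--Schwarz inequality and \eqref{ls1} now give
$\Sigma^j\ll X^\eps A^{j-1/2}Y$. Hence
\[
\Sigma\ll X^\eps A^{1-1/(2j)}B\ll X^{1-\eta/(2j)+\eps},
\]
and any $\delta<\eta/(2j)$ is acceptable.
\end{proof}

\section{Gauss sums with multiplicative weights}\label{logsec}

\begin{prop}\label{logprop}
Suppose that $n\nmid2k$. For $X\geq1$, and uniformly over completely
multiplicative functions $f$ on the ideals of $\OO_K$ with $|f|\leq1$, we have
\[
\sum_{N\fC\leq X}f(\fC)G(\fC)\ll\frac X{\log2X}.
\]
\end{prop}

\begin{proof}
We may assume that $X$ is large. The function $H:=fG$ is supported on $\II$
and also satisfies \eqref{tm}. The elements of $\II$ are squarefree, their
divisors lie in $\II$, and $\sum_{N\fC\leq X}\log(X/N\fC)\ll X$. Therefore
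\[
\log X\sum_{N\fC\leq X}H(\fC)
=\sum_{\substack{\fP,\fB\in\II\\ N(\fP\fB)\leq X}}H(\fP\fB)\log N\fP+O(X).
\]
Let $\eta:=1/(2C+2)$. We write the sum on the right as
$\Sigma_1+\Sigma_2+\Sigma_3$, according to the three ranges
\[
N\fP\leq X^\eta;\qquad
N\fB\leq X^\eta<N\fP;\qquad
N\fP,\ N\fB>X^\eta.
\]
It suffices to show that each $\Sigma_i$ is $O(X)$. For $\Sigma_3$ this follows
from \eqref{tm} and Proposition \ref{type2prop}.

Consider the part of $\Sigma_1$ with $N\fP\sim A$, where $1\leq A\leq X^\eta$.
By \eqref{tm} it is bounded by
\[
\sum_{N\fB\leq X/A}\Big|
\sum_{\substack{\fP\in\II,\ N\fP\sim A\\ N\fP\leq\min(X^\eta,\,X/N\fB)}}
H(\fP)\Psi_{\fP}(\fB)\log N\fP\Big|.
\]
We have $X/A\geq(2A)^C$. So we can apply the Cauchy--Schwarz inequality and
\eqref{ls1}, with $Y=X/A$ and $Y_{\fP}=X/N\fP$. The last display is then
\[
\ll\Big(\frac XA\Big)^{1/2}\Big(\frac XA\cdot A^{1+\eps}\Big)^{1/2}\log2A
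\ll XA^{-1/3}.
\]
Summing over $A=1,2,4,\dots$ gives $\Sigma_1\ll X$.

In $\Sigma_2$ we use \eqref{tm} with the two factors in the opposite order. The
part with $N\fB\sim A$, where $\frac12\leq A\leq X^\eta$, is bounded by
\[
\sum_{N\fP\leq X/A}\log N\fP\,\Big|
\sum_{\substack{\fB\in\II,\ N\fB\sim A\\ N\fB\leq\min(X^\eta,\,X/N\fP)}}
H(\fB)\Psi_{\fB}(\fP)\Big|.
\]
By the Cauchy--Schwarz inequality, Chebyshev's bound and \eqref{ls2}, this is
again $O(XA^{-1/3})$. Summing over $A=\frac12,1,2,\dots$ gives
$\Sigma_2\ll X$.
\end{proof}

\begin{remark}
The bound cannot be improved uniformly in $f$. To see this, take
$f(\fP)=\overline{G(\fP)}$ for $N\fP>X/2$ and $f(\fP)=0$ otherwise. Thus
Conjecture \ref{primeconj} needs information beyond \eqref{tm}.
\end{remark}

\section{Proofs of Theorems \ref{mainthm} and \ref{rthm}}
For $\fp\nmid n$, a character whose order divides $n$ has
\[
b(\fp):=\gcd(n,N\fp-1)-1
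\]
possible non-trivial local components at $\fp$, each of conductor $\fp$. At
each $\fp\mid n$ there are $O(1)$ possibilities. By the Chebotarev density
theorem,
\begin{equation}\label{wdef}
\sum_{\substack{N\fp\leq X\\ \fp\nmid n}}\frac{b(\fp)}{N\fp}
=w\log\log X+O(1),
\quad\text{where}\quad
w:=\sum_{\substack{m\mid n\\ m>1}}\frac{\varphi(m)}{[F(\mu_m):F]}.
\end{equation}
Wood's count of abelian extensions by conductor \cite{Wo} gives
\begin{equation}\label{wood}
|\XX_n(X)|\asymp X(\log X)^{w-1}
\end{equation}
for large $X$. We also use the standard bound
\begin{equation}\label{multbd}
\sum_{N\fq\leq Y}a(\fq)\ll\frac Y{\log2Y}
\exp\Big(\sum_{N\fp\leq Y}\frac{a(\fp)}{N\fp}\Big),
\end{equation}
valid for non-negative multiplicative $a$ that is supported on squarefree
ideals and bounded on primes. It follows from the identity
$\log N\fq=\sum_{\fp\mid\fq}\log N\fp$ and Chebyshev's bound, as in
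\cite[Theorem~01]{HT}.

\begin{proof}[Proof of Theorem \ref{mainthm}]
The indicator function of a signature is a linear combination of the functions
$\omega(\chi):=\prod_{v\in V}\chi_v(-1)$, where $V$ is a set of real places.
Each $\omega$ is a homomorphism. By \eqref{wood} it suffices to prove that
\begin{equation}\label{goal}
\mathcal S:=\sum_{\chi\in\XX_n(X)}\omega(\chi)\chi(\fm)\g_{\bt}(\chi)
\ll X(\log X)^{w-1-\kappa/4}.
\end{equation}

\emph{Case 1: $n\nmid2k$.} Call a character $\chi_0$ with $\chi_0^n=1$
\emph{reduced} if none of its local components equals $(\frac\cdot\fP)_n$ with
$\fP$ admissible. Every $\chi$ with $\chi^n=1$ factors uniquely as
$\chi_0\chi_{\fA}$, where $\chi_0$ is reduced, $\fA\in\II$, and the two
conductors are coprime. A reduced character omits $[K:F]$ possible components
at a set of primes of density $1/[M:F]$. So $w\geq\kappa$, and by \eqref{wdef}
and \eqref{multbd} the number of reduced characters of conductor norm at most
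$Y$ is
\begin{equation}\label{reduced}
\ll Y(\log2Y)^{w-\kappa-1}.
\end{equation}

Fix a reduced $\chi_0$ of conductor $\ff_0$. For admissible $\fP\mid\fp$ put
\[
f(\fP):=\omega(\chi_{\fP})\chi_{\fP}(\fm)\,
\chi_0(\fp)^k\chi_{\fP}(\ff_0)^k.
\]
Put $f(\fP):=0$ for the other primes, and extend $f$ completely
multiplicatively. Then $f(\fA)=0$ unless $N_{K/F}\fA$ is prime to $\ff_0$. When
it is, \eqref{crt} shows that the summand of $\mathcal S$ at
$\chi_0\chi_{\fA}$ equals
\[
\omega(\chi_0)\chi_0(\fm)\g_{\bt}(\chi_0)\cdot f(\fA)G(\fA).
\]
The character $\chi_0\chi_{\fA}$ has order exactly $n$ whenever $\fA\neq(1)$.
Proposition \ref{logprop} and \eqref{reduced} therefore give, with
$J:=\lceil\log X\rceil$,
\begin{align*}
\mathcal S&\ll\sum_{\substack{\chi_0\ \mathrm{reduced}\\ N\ff_0\leq X}}
\frac{X/N\ff_0}{\log(2X/N\ff_0)}
\ll X\sum_{j=1}^{J}\frac{j^{w-\kappa-1}}{J+1-j}\\
&\ll X(\log X)^{w-\kappa-1}\log\log X.
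\end{align*}
This is stronger than \eqref{goal}.

\emph{Case 2: $n\mid2k$.} Choose one prime $\fP$ above each admissible $\fp$.
Every $\chi$ with $\chi^n=1$ factors uniquely as
\[
\chi=\chi_0\prod_{\fp\mid\fq}\chi_{\fP}^{u_{\fp}},\qquad u_{\fp}\in U.
\]
Here $\fq$ is a squarefree product of admissible primes, the conductor of
$\chi_0$ is prime to $\fq$, and $\chi_0$ has no local component of order $n$ at
an admissible prime. We have $uk\equiv k\pmod n$ for all $u\in U$. So the
factors produced by repeated use of \eqref{crt} do not depend on the
$u_{\fp}$. Neither do the signature, the order and the conductor of $\chi$.
For fixed $\chi_0$ and $\fq$, the sum over the $u_{\fp}$ therefore has modulus
at most $\prod_{\fp\mid\fq}h(\fp)$, with $h$ as in Lemma \ref{hlem}.

It follows that $\mathcal S\ll\sum_{N\fq\leq X}a(\fq)$, where $a$ is the
multiplicative function supported on squarefree ideals prime to $n$ with
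\[
a(\fp):=\begin{cases}
b(\fp)-\varphi(n)+h(\fp)&\text{if $\fp$ is admissible},\\
b(\fp)&\text{otherwise}.
\end{cases}
\]
We have $\varphi(n)/[M:F]\geq\kappa$. So \eqref{wdef} and Lemma \ref{hlem} give
\[
\sum_{N\fp\leq X}\frac{a(\fp)}{N\fp}
\leq\Big(w-\frac\kappa4\Big)\log\log X+O(1),
\]
and \eqref{goal} follows from \eqref{multbd}.

This proves the estimate with $c=\kappa/4$, and $\kappa=1$ when $F=\Q$.
Finally, the tuple $\bt=(1,\dots,1)$ of length $s$ is unbalanced, because
$\theta_{\bt}(1)=s(1/n-1/2)\neq0$. The root number is $\g(\chi)$ times a factor
that depends only on the signature. So both equidistribution statements follow
from Weyl's criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rthm}]
We take $F=\Q$. If $n\nmid2k$, we apply Proposition \ref{logprop} with
$f(\fP)=e(y)$ for all $\fP$, multiply by $e(-ry)$, and integrate over
$0\leq y\leq1$. This isolates the ideals with $r$ prime factors and gives the
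result.

Suppose that $n\mid2k$. Write each character as $\chi_{\fB}\chi_{\fP}$, where
$p=N\fP$ is the largest prime factor of the conductor. Then
$N\fB\leq X^{1-1/r}$. If $n\mid k$, then \eqref{crt} and Theorem \ref{weil}
give $G(\fB\fP)=(-1)^sG(\fB)\xi_{\bt}(\fP)$.

If instead $k\equiv n/2\pmod n$, the factor in \eqref{crt} is the product of
Jacobi symbols $(\frac p{N\fB})(\frac{N\fB}p)$. For fixed $\fB$ this depends
only on $p$ modulo $4$, and so does the quadratic Gauss sum $g_{n/2}(\fP)$. We
apply Theorem \ref{weil} to the tuple $(\bt,n/2)$, which has the same function
$\theta$ as $\bt$.

In both cases $G(\fB\fP)=c(\fB,p\bmod4)\,\xi(\fP)$, where $|c|\leq1$ and $\xi$
is a fixed angular character. For given $\fB$, the prime $p$ runs over an
interval that ends at $X/N\fB\geq X^{1/r}$. By \eqref{hecke}, the whole sum is
\[
\ll\sum_{N\fB\leq X^{1-1/r}}\frac X{N\fB\,(\log X)^2}\ll\frac X{\log X}.
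\qedhere
\]
\end{proof}

\section{Balanced tuples and proof of Theorem \ref{primethm}}\label{primesec}
In this section $F=\Q$, and implied constants do not depend on $n$. Let $\psi$
be an odd character of $U$, induced by the primitive character $\psi^*$. Then
\begin{equation}\label{bernoulli}
\sum_{u\in U}\theta_{\bt}(u)\psi(u)
=B_{1,\psi^*}\prod_{p\mid n}\big(1-\psi^*(p)\big)
\sum_{i=1}^s\overline{\psi}(t_i).
\end{equation}
The generalised Bernoulli number $B_{1,\psi^*}=-L(0,\psi^*)$ is non-zero, see
\cite[Chap.~4]{Wa}.

\begin{proof}[Proof of Corollary \ref{periodcor}]
Take $n=\ell$. Every odd $\psi$ is then primitive. By \eqref{bernoulli}, a
balanced tuple contains each $t\in U$ as often as it contains $-t$. Characters
of order $\ell$ are even, so $\overline{\g(\chi^t)}=\g(\chi^{-t})$. Theorem
\ref{mainthm} and Weyl's criterion now show that
$(\g(\chi^t))_{1\leq t\leq(\ell-1)/2}$ is equidistributed on the torus of
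dimension $(\ell-1)/2$. Each field $L$ corresponds to $\ell-1$ characters
$\chi$, and for any of them
\[
\ell\eta_L=\mu(q)+\sqrt q\,\sum_{t=1}^{\ell-1}\g(\chi^t).
\]
The result follows.
\end{proof}

For composite $n$ there can be other balanced tuples, but not many more.

\begin{lemma}\label{countlem}
For $s\geq1$ and $\eps>0$, the number of balanced $\bt\in U^s$ is
$O_{s,\eps}(n^{s/2+\eps})$.
\end{lemma}

\begin{proof}
We may assume that $n$ is large in terms of $s$ and $\eps$. If
$n\equiv2\pmod4$, put $n':=n/2$ and $\mathcal C:=\{\pm1,\pm2\}$. Otherwise put
$n':=n$ and $\mathcal C:=\{\pm1\}$. We identify $U$ with $(\Z/n'\Z)^\times$.
For $x\in U$, the sum over the primitive characters modulo $n'$ is
\[
R(x):=\sum_{\psi\ \mathrm{primitive}}\psi(x)
=\sum_{m\mid\gcd(n',\,x-1)}\varphi(m)\mu(n'/m).
\]
Hence $|R(x)|\leq\gcd(n',x-1)$. Also $R(1)\gg_\eps n^{1-\eps}$, because
$n'\not\equiv2\pmod4$.

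Let $\bt$ be balanced, and let $\psi$ be odd and primitive modulo $n'$. By
\eqref{bernoulli}, we have $\sum_i\overline\psi(t_i)=0$ if $n'=n$, and
$(1-\psi(2))\sum_i\overline\psi(t_i)=0$ otherwise. Fix an index $j$, multiply
by $\psi(t_j)$, and sum over these $\psi$. This gives a relation
\[
\sum_{i=1}^s\sum_{c\in\mathcal C}\pm R(ct_jt_i^{-1})=0.
\]
The term with $i=j$ and $c=1$ is $\pm R(1)$. So some other term has modulus at
least $R(1)/(4s)$. The remaining terms with $i=j$ have modulus at most $3$.
Hence there are $i\neq j$, $c\in\mathcal C$ and $m\mid n'$ such that
\begin{equation}\label{link}
t_i\equiv ct_j\pmod m\quad\text{and}\quad m\gg_{s,\eps}n^{1-\eps}.
\end{equation}

For each $j$ choose such an $i$ and join the two by an edge. This defines a
graph on $\{1,\dots,s\}$ without isolated vertices, so it has at most $s/2$
components. By \eqref{link} and the divisor bound, the entry at one end of an
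edge leaves $O_{s,\eps}(n^{2\eps})$ choices for the entry at the other end.
Thus each of the $O_s(1)$ possible graphs comes from
$O_{s,\eps}(n^{s/2+2s\eps})$ tuples.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primethm}]
Let $s$ be a positive multiple of $4$, and let $m\geq1$. For admissible $\fP$
and $j\in\Z/n\Z$ put
\[
W_{m,j}(\fP):=\sum_{u\in U}e\Big(\frac{ju}n\Big)\g(\chi_{\fP}^u)^m.
\]
Thus $W_{m,0}(\fP)$ is the $m$th Weyl sum of the points in the definition of
$D_n(N\fP)$. By \eqref{conj}, each $W_{m,j}(\fP)$ is real or purely imaginary,
so its $s$th power is non-negative. Orthogonality modulo $n$ gives
\begin{equation}\label{momentid}
|W_{m,0}(\fP)|^s\leq\sum_{j\bmod n}W_{m,j}(\fP)^s
=n\sum_{\substack{\bt\in U^s\\ n\mid k(\bt)}}\xi_{\bt}(\fP)^m,
\end{equation}
with $\xi_{\bt}$ as in Theorem \ref{weil}.

Let $\mathbb E_X$ denote the average over admissible $\fP$ with $N\fP\leq X$.
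If $\bt$ is unbalanced, then $\xi_{\bt}^m$ is angular, and \eqref{hecke} gives
$\mathbb E_X\,\xi_{\bt}(\fP)^m\to0$ as $X\to\infty$. So \eqref{momentid} and
Lemma \ref{countlem} yield
\[
\limsup_{X\to\infty}\mathbb E_X|W_{m,0}(\fP)|^s\ll_{s,\eps}n^{s/2+1+\eps},
\]
with an implied constant that does not depend on $m$. We choose $s>1/\eps$ and
apply H\"older's inequality to obtain
\[
\limsup_{X\to\infty}\mathbb E_X|W_{m,0}(\fP)|\ll_\eps n^{1/2+2\eps}.
\]

The Erd\H os--Tur\'an inequality gives
\[
D_n(N\fP)\ll\frac1n+\frac1{\varphi(n)}\sum_{m=1}^n\frac{|W_{m,0}(\fP)|}m.
\]
Exactly $\varphi(n)$ admissible primes lie above each $p\equiv1\pmod n$. So
$\mathbb E_XD_n(N\fP)$ is the average in the statement of the theorem, and its
upper limit is $O_\eps(n^{-1/2+3\eps})$. The assertion about arcs follows from
the definition of discrepancy.
\end{proof}

\end{document}
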